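# Enhanced Dimension Reduction for Learning Gaussian Mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** An estimator is proposed for a mixture of $k$ identity-covariance Gaussians in $\mathbb R^d$, with no condition on the means or the weights. It reduces the dimension with a basis in which principal components are enhanced by estimates of what the projection has missed. For each fixed $k$ it runs in polynomial time. It reaches total variation error $\varepsilon$ from $O(k^2d/(\varepsilon^2\log^2k))$ observations, plus a term that is logarithmic in $d$. The previous bound for this problem was $k^9d/\varepsilon^4$, up to logarithms. We also prove a low-degree lower bound that matches our leading term up to a universal constant. Under the low-degree hypothesis, this determines the sample size needed by polynomial-time estimators in high dimension. It exceeds the information-theoretic sample size by a factor of $k$, up to logarithms.

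**Key words:** Basis alignment, Density estimation, Dimension reduction, Gaussian mixture, Statistical-computational gap.

## 1 Introduction

This paper asks how many observations a polynomial-time method needs in order to learn a high-dimensional Gaussian mixture. The data are $n$ independent draws from a mixture of at most $k$ Gaussians in $\mathbb R^d$ with identity covariance. The means may be arbitrarily close or far apart, and the weights may be arbitrarily small. The goal is to return a mixture within total variation distance $\varepsilon$ of the truth. Polynomial time means polynomial in $n$ and $d$ for each fixed $k$.

Most efficient methods rely on projection. Following Vempala and Wang (2004), they keep the leading principal components and then search the resulting low-dimensional space. Suresh et al. (2014) showed that $\widetilde O(k^9d/\varepsilon^4)$ observations suffice in this way, even with unequal spherical variances. They also showed that order $kd/\varepsilon^2$ observations are necessary. Diakonikolas and Kane (2020) improved the dependence of the running time on $k$, with a sample size that is quasi-polynomial in $k$.

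The weakness of principal components is that they need not be aligned with the means. They can miss a displacement of length $(d/n)^{1/4}$, which explains the factor $\varepsilon^{-4}$. Searching the whole space avoids this loss. Ashtiani et al. (2020) attain $\widetilde O(kd/\varepsilon^2)$, but in time exponential in $d$.

For fixed $k$ and means in a fixed ball, Doss et al. (2023) proved that the minimax Hellinger rate is $\sqrt{d/n}$. They asked whether it is attainable efficiently when $k\ge3$. The closest work to ours is a preprint of He and Cheng (2026), which answers this question by adding contractions of Hermite moment tensors to the principal subspace. (We describe that preprint from recollection and use none of its results.) To our knowledge, neither unrestricted means nor the correct dependence on $k$ has been treated. The efficient sample complexity has therefore remained between $kd/\varepsilon^2$ and $k^9d/\varepsilon^4$.

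We close this gap in high dimension, under the low-degree hypothesis. The *key idea* comes from Jiao, Chan and Yau (2022), who met the same misalignment in change-point detection for functional data. They split the data orthogonally and add to the covariance a rank-one term built from a rough estimate of the jump. Only the direction of that estimate matters, so it need not be consistent. We add one such term for each mixture component, built from the discrepancy between the data and the projected model. Combined with localized principal components, this gives the sample size
$$\frac{k^2d}{\varepsilon^2\log^2k}$$
up to a universal constant and a lower-order term. The upper bound is unconditional. The matching lower bound is proved for low-degree polynomials, and it extends to all polynomial-time methods under Assumption 1 below.

Section 2 describes the procedure, and Section 3 states the theoretical results. Section 4 explains by example why the alignment steps are needed. Section 5 concludes. All proofs are in the Appendix.

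## 2 Discrepancy-aligned Estimation Procedure

### 2.1 Projection-based Estimator

The observations are i.i.d. from
$$P_G=\sum_{j}w_j\,\mathcal N(\mu_j,I_d),\tag{2.1}$$
where the sum has at most $k$ terms and $k\ge2$. The unobserved component label of an observation $X$ is denoted by $J$. Throughout,
$$\ell=\log(ek),\qquad s=\sqrt{d/n}.$$
The letters $C,c$ denote positive universal constants, and $a\lesssim b$ means $a\le Cb$. We write $\|\cdot\|$ for the Euclidean or operator norm and $\|\cdot\|_F$ for the Frobenius norm. Total variation distance is denoted by $\mathrm{TV}$, and $H^2(P,Q)=\int(\sqrt p-\sqrt q)^2$.

For a subspace $V$ with orthogonal projection $\Pi_V$, put
$$Y=\Pi_VX,\qquad Z=X-Y,\qquad m_j=\Pi_V\mu_j,\qquad r_j=\mu_j-m_j.$$
Then $Z=r_J+\xi$, where $\xi$ is standard normal on $V^\perp$ and independent of $(J,Y)$. We call $r_j$ the *residual* of component $j$. The *responsibilities* are
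$$\pi_j(y)=\Pr(J=j\mid Y=y)=\frac{w_je^{-\|y-m_j\|^2/2}}{\sum_lw_le^{-\|y-m_l\|^2/2}}.$$
They depend only on the weights and the projected means.

Let $G_V$ be the mixture with means $m_j$. Once $V$ has small dimension, $G_V$ can be found by enumeration. The task is therefore to choose $V$ so that $P_{G_V}$ is close to $P_G$. The $k$ leading principal components essentially guarantee
$$\Big\|\sum_jw_jr_jr_j^\top\Big\|\lesssim s.\tag{2.2}$$
This controls the terms of the density that are quadratic in the residuals. It controls the linear terms only at the scale $\sqrt s$. The same distinction between linear and quadratic terms underlies He and Cheng (2026).

### 2.2 Selection of Basis Vectors

Given $V$ and its responsibilities, a new batch $B$ of observations $(y_i,z_i)$ is used in one of two ways.

*Enhancement step.* For a radius $\tau$, let $\mathrm{clip}(z)=z\min\{1,\tau/\|z\|\}$. The projected model predicts that $Z$ has conditional mean zero. We measure its discrepancy from the data by
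$$\hat\delta_j=\frac1{|B|}\sum_{i\in B}\pi_j(y_i)\,\mathrm{clip}(z_i).\tag{2.3}$$
With $\widehat\Sigma$ the second-moment matrix of the batch and any $\rho>0$, the enhanced covariance is
$$\widehat K=\Pi_V\widehat\Sigma\,\Pi_V+\rho\sum_j\hat\delta_j\hat\delta_j^\top .$$
Its two parts act on orthogonal subspaces. We keep its range, which for $|B|\ge\dim V$ is almost surely
$$V^+=V\oplus W,\qquad W=\mathrm{span}\{\hat\delta_j\}.$$
Apart from clipping, $\hat\delta_j$ is the direction of an EM update (Dempster et al., 1977). It mixes the residuals of overlapping components, so it does not estimate $r_j$. This is harmless because only the span is used.

*Local step.* For each $j$, take the $k$ leading eigenvectors in $V^\perp$ of
$$\sum_{i\in B}\pi_j(y_i)\,z_iz_i^\top ,\tag{2.4}$$
and add all of them to $V$. Whenever the ambient space has dimension at most $k$, we take the whole space. Reweighted principal components were used for clustering by Brubaker and Vempala (2008).

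### 2.3 Estimation

The responsibilities are unknown. We enumerate them and select a candidate at the end, in the manner of Feldman et al. (2006) and Suresh et al. (2014).

Fix an orthonormal basis of $V$. A *guess for $V$* consists of:

- at most $k$ positive weights that are multiples of $n^{-4}$ and sum to one;
- equally many points of the lattice $n^{-4}\mathbb Z^{\dim V}\subset V$, each within distance $n$ of the projection of some non-reserved observation (see step 1 below).

There are at most $n^{Ck\dim V}$ guesses. Each one defines responsibilities, and also a mixture on $\mathbb R^d$ with means in $V$.

For sufficiently large universal constants $C_0,C_2,C_3$, set
$$T=\lceil k^{1/3}\rceil,\quad N=\lfloor n/8\rfloor,\quad N'=\lfloor N/T\rfloor,\quad \tau=C_2\big(\sqrt d+\sqrt{\log n}\big).$$
If $n<\max\{d,C_3k^4\}$, return $\mathcal N(0,I_d)$. Otherwise proceed as follows.

1. Reserve $\lfloor n/2\rfloor$ observations. Branch over all sets $O$ of at most $100C_0k\ell$ of the other indices, and delete $O$. From the remainder form disjoint batches $B_0$ and $B_+$ of size $N$, and $B_1,\dots,B_T$ of size $N'$.
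2. Let $V_1$ be spanned by the $k$ leading eigenvectors of $\sum_{i\in B_0}X_iX_i^\top$.
3. For $t=1,\dots,T$, branch over all guesses for $V_t$. Apply the enhancement step with $B_+$, and put every guess for $V_t^+$ on a list of candidates. Apply the local step to $V_t$ with $B_t$ to obtain $V_{t+1}$.
4. Use the reserved observations to choose $\widehat G$ from the list by the minimum distance rule of Lemma 4.

Every subspace has dimension at most $3Tk^2$, and a branch contains at most $T+1$ guesses. The list therefore has at most $n^{Ck^4}$ members. The running time is $(nd)^{O(k^4)}$, counting real arithmetic, exponentials, eigendecompositions and Gaussian draws as primitives.

## 3 Theoretical Results

### 3.1 Convergence Rate

The output $\widehat G$ has at most $k$ components. Its error is bounded as follows.

**Theorem 1.** *Let $k,n\ge2$ and $d\ge1$.*

*(i) For every mixture (2.1), with probability at least $0.9$,*
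$$\mathrm{TV}(P_{\widehat G},P_G)\le C\,\frac{k}{\ell}\sqrt{\frac dn}+Ck^2\sqrt{\frac{\log n}n}.$$

*(ii) If $\max_j\|\mu_j\|\le R$ for some $R\ge1$, then with probability at least $0.9$,*
$$\mathrm{TV}(P_{\widehat G},P_G)\le e^{CR^2}\sqrt{\frac{kd}n}+Ck^2\sqrt{\frac{\log n}n}.$$

The estimator does not use $R$. For bounded means it improves automatically to a leading term of order $\sqrt{kd/n}$. Solving (i) for $n$ gives the sample size.

**Corollary 1.** *For $\varepsilon\in(0,1/2)$, error $\varepsilon$ is attained with probability at least $0.9$ once*
$$n\ge C\left\{\frac{k^2d}{\varepsilon^2\ell^2}+\frac{k^4\log(kd/\varepsilon)}{\varepsilon^2}\right\}.$$

### 3.2 Computational Lower Bound

Fix an integer $m\ge1$, a mass $\theta\in(0,1]$ and a radius $R\ge1$, and put $w=\theta/m$. Draw $v_1,\dots,v_m$ independently and uniformly from $\{\pm d^{-1/2}\}^d$, and consider
$$P_v=(1-\theta)\mathcal N(0,I)+\frac w2\sum_{a=1}^m\big\{\mathcal N(Rv_a,I)+\mathcal N(-Rv_a,I)\big\}.\tag{3.1}$$
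Under $\mathbb P_1$ the $n$ observations come from this random mixture. Under $\mathbb P_0$ they come from $P_0=\mathcal N(0,I)$. Define
$$\mathrm{Adv}_D=\sup_f\frac{\mathbb E_1f}{(\mathbb E_0f^2)^{1/2}},$$
where $f$ ranges over nonzero polynomials of degree at most $D$ in the data.

**Theorem 2.** *Let $n_*=\lfloor d/(240R^4w^2)\rfloor$. If $n\le n_*$ and $D\le\min\{d/m^2,\,n_*w^2\}$, then $\mathrm{Adv}_D^2\le2\cdot5^{m^2}$.*

The bound does not depend on $d$, and the permitted degree grows linearly in $d$. The size $n_*$ is of the order of the spectral threshold. Hardness below that threshold was conjectured for clustering by Lesieur et al. (2016), and Even et al. (2024) gave low-degree evidence. Canonne et al. (2023) prove a related bound for robust mean testing. Theorem 2 adapts this known mechanism to many components of small weight. What is new is that Theorem 1 meets the resulting bound on every mixture.

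To pass from polynomials to general algorithms we need the following hypothesis.

**Assumption 1.** Fix $m,\theta,R$, and let $n/d$ tend to a positive constant. Suppose $\mathrm{Adv}_D$ stays bounded for some $D$ growing linearly in $d$. Then no polynomial-time test has rejection probability tending to zero under $\mathbb P_0$ and bounded away from zero under $\mathbb P_1$.

This is the one-sided form of the low-degree hypothesis (Hopkins, 2018; Kunisky et al., 2022; Li, 2025), restricted to the model (3.1). It is unproved, and some more general versions are false (Buhai et al., 2025). It is used only in the next result. There, an estimator may output any density that can be evaluated in polynomial time.

**Corollary 2.** *Suppose Assumption 1 holds.*

*(a) Fix $k\ge3$ and $\varepsilon\le1/8$. No polynomial-time estimator using $n\le ck^2d/(\varepsilon^2\ell^2)$ observations achieves $\mathrm{TV}\le\varepsilon$ with probability $0.9$ for all mixtures (2.1) and all large $d$.*

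*(b) Fix $\theta\in(0,1)$. No polynomial-time estimator using $n\le cd/\{\theta^2\log^2(e/\theta)\}$ observations achieves $H^2\le\theta/100$ with probability $0.9$ for all three-component mixtures and all large $d$.*

Part (a) matches Corollary 1, including the power of $\log k$. Part (b) shows that the bounded-means condition cannot be dropped from the question of Doss et al. (2023). Without it, the efficient Hellinger rate is $(d/n)^{1/4}$ up to a logarithm when $k$ is fixed and $d$ is large. Theorem 1 attains that rate because $H^2\le2\,\mathrm{TV}$.

### 3.3 Comparison with Unrestricted Estimators

To compare sample sizes as $d\to\infty$, we need a version of the known $\widetilde O(kd/\varepsilon^2)$ bound whose leading term has no factor $\log d$.

**Proposition 1.** *For each $\varepsilon\in(0,1/2)$ there is an estimator, not restricted in running time, whose total variation error is at most*
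$$\varepsilon+C\sqrt{\frac{kd\log(k/\varepsilon)+k^2\log n}{n}}$$
*with probability at least $0.9$.*

Thus, for fixed $k,\varepsilon$ and large $d$, unrestricted estimators need only $n/d\lesssim k\log(k/\varepsilon)/\varepsilon^2$. Under Assumption 1, polynomial-time estimators need $n/d$ of order exactly $k^2/(\varepsilon^2\ell^2)$.

## 4 Necessity of Alignment

Two examples show what (2.2) leaves uncontrolled. They are not used in the proofs.

1. Take one component with mean orthogonal to $V$ and $\|\mu\|^2=s\le1$. Then (2.2) holds, but $\mathrm{TV}(P_G,P_{G_V})$ is of order $\sqrt s$. The enhancement step removes this error.
2. Take $k/2$ widely separated centres $c_a\in V$, with components of weight $1/k$ at $c_a\pm r_a$. Let the $r_a$ be mutually orthogonal, with $\|r_a\|^2=ks/2\le1$. Then (2.2) holds and every discrepancy (2.3) has mean zero, but the projection error is of order $ks$. The local step removes this error, which is what allows the gain of a factor $\log k$.

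## 5 Conclusions

Enhancing principal components with estimated discrepancies gives a polynomial-time estimator of Gaussian mixtures with arbitrary means and weights. Its leading sample size $k^2d/(\varepsilon^2\log^2k)$ matches a low-degree lower bound up to a constant.

The result has three limits. Optimality among all polynomial-time methods rests on Assumption 1, and it concerns dimensions large enough for the first term in Corollary 1 to dominate. The exponent of the running time grows with $k$, so the estimator is a theoretical construction and we report no experiments. Finally, we do not treat the unequal variances allowed by Suresh et al. (2014).

## Appendix: Proofs

### A.1 Auxiliary Lemmas

We use the following standard facts. For (F2) and (F4), see Vershynin (2018).

- **(F1)** If $S\succeq0$ and $g$ is standard normal, then $|g^\top Sg-\mathrm{tr}\,S|\le2\|S\|_F\sqrt x+2\|S\|x$ with probability at least $1-2e^{-x}$ (Laurent and Massart, 2000).
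- **(F2)** A standard Gaussian $k\times q$ matrix has norm at most $\sqrt k+\sqrt q+\sqrt{2x}$ with probability at least $1-e^{-x}$.
- **(F3)** Let $S$ be a sum of independent $[0,1]$-valued variables, with $ES=\nu$. By Chernoff's bound, each of $S\ge\nu/2-x$ and $S\le2\nu+x$ fails with probability at most $e^{-x}$.
- **(F4)** The unit ball and the unit sphere of $\mathbb R^q$ have $\eta$-nets of size at most $(1+2/\eta)^q$.

The first lemma does not depend on the size of the signal. This is what permits unbounded means.

**Lemma 1.** *Let $k,q\le d$. Let $\Theta$ be a fixed matrix with $q$ columns and rank at most $k$, and let $\Xi$ be a standard Gaussian matrix of the same shape. Let $D=\mathrm{diag}(\sqrt{a_i})$ with fixed $a_i\in[0,1]$. Put $B=D(\Theta+\Xi)$, and let $\Pi$ project onto the $k$ leading eigenvectors of $B^\top B$. For $x\ge1$, with probability at least $1-3e^{-x}$,*
$$\|D\Theta(I-\Pi)\|^2\lesssim\Big\{(d+x)\sum_ia_i^2\Big\}^{1/2}+d+x.$$

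*Proof.* The case $q\le k$ is trivial. Otherwise let $Q$ project onto the column space of $D\Theta$, and put $S=D(I-Q)D$. Then
$$B^\top B=B^\top QB+\mathrm{tr}(S)\,I+\Delta,\qquad \Delta=\Xi^\top S\,\Xi-\mathrm{tr}(S)\,I.$$
Since $0\preceq S\preceq D^2$, we have $\|S\|\le1$ and $\|S\|_F^2\le\sum_i a_i^2$. Applying (F1) on a $1/4$-net of the sphere bounds $\|\Delta\|$ by a constant times the right-hand side of the lemma, with probability at least $1-2e^{-x}$.

The matrix $B^\top QB$ has rank at most $k$. By Weyl's inequality, the $(k+1)$-th eigenvalue of $B^\top QB+\Delta$ is at most $\|\Delta\|$. This matrix has the same leading eigenvectors as $B^\top B$, so $\|QB(I-\Pi)\|^2\le2\|\Delta\|$.

Finally, $QB=D\Theta+QD\Xi$, and $QD$ has rank at most $k$ and norm at most one. Thus $\|QD\Xi\|^2\lesssim d+x$ with probability at least $1-e^{-x}$, by (F2). ∎

In the next two lemmas $V$ is fixed, and $E_Y$ denotes expectation over a new copy of $Y$.

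**Lemma 2.** *Compute (2.3) from $N$ observations with the true responsibilities. Put $\tilde r_j=E\,\mathrm{clip}(r_j+\xi)$ and $\tilde g=\sum_j\pi_j\tilde r_j$. With probability at least $0.99$,*
$$E_Y\|(I-\Pi_W)\tilde g(Y)\|\le10\,\tau\sqrt{k/N}.$$
*Moreover $\|\tilde r_j\|\le\|r_j\|$, and $\|\tilde r_j-r_j\|\le1/n$ whenever $\|r_j\|\le\tau/2$.*

*Proof.* Let $f_1,\dots,f_{k'}$, with $k'\le k$, be an orthonormal basis of the span of the $\pi_j$ in $L^2$ of the law of $Y$. Since $\tilde g(Y)=E\{\mathrm{clip}(Z)\mid Y\}$, we have
$$\tilde g=\sum_af_a\gamma_a,\qquad\gamma_a=E\{f_a(Y)\,\mathrm{clip}(Z)\}.$$
The average $\hat\gamma_a=N^{-1}\sum_if_a(y_i)\,\mathrm{clip}(z_i)$ is a linear combination of the $\hat\delta_j$, so it lies in $W$. It satisfies $E\|\hat\gamma_a-\gamma_a\|^2\le\tau^2/N$. By orthonormality,
$$E_Y\|(I-\Pi_W)\tilde g(Y)\|^2=\sum_a\|(I-\Pi_W)\gamma_a\|^2\le\sum_a\|\hat\gamma_a-\gamma_a\|^2 .$$
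Markov's and Jensen's inequalities give the first claim.

Clipping is odd and 1-Lipschitz, so $\|\tilde r_j\|=\|E\{\mathrm{clip}(r_j+\xi)-\mathrm{clip}(\xi)\}\|\le\|r_j\|$. If $\|r_j\|\le\tau/2$, then $\|\tilde r_j-r_j\|\le E(\|\xi\|-\tau/2)_+\le1/n$ by Gaussian concentration. ∎

For a set $\mathcal S$ of components, write
$$w(\mathcal S)=\sum_{j\in\mathcal S}w_j,\qquad g_{\mathcal S}(y)=\sum_{j\in\mathcal S}\pi_j(y)r_j,\qquad M_{\mathcal S}(y)=\sum_{j\in\mathcal S}\pi_j(y)r_jr_j^\top.$$

**Lemma 3.** *Let $W\subset V^\perp$, and suppose $\|r_j\|^2\le\Lambda$ for all $j\in\mathcal S$. Then*
$$2\,\mathrm{TV}(P_G,P_{G_{V\oplus W}})\le2w(\mathcal S^c)+\sqrt2\,e^{\Lambda/2}E_Y\|M_{\mathcal S}(Y)\|_F+E_Y\|(I-\Pi_W)g_{\mathcal S}(Y)\|.$$

*Proof.* Put $L_r(z)=e^{\langle r,z\rangle-\|r\|^2/2}$. The law of $Y$ is the same under both mixtures. Given $Y=y$, the two densities of $Z$ with respect to the standard normal law are $\sum_j\pi_jL_{r_j}$ and $\sum_j\pi_jL_{\Pi_Wr_j}$. Components outside $\mathcal S$ contribute at most $2w(\mathcal S^c)$ to the $L^1$ distance.

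For the others, write $L_r=1+\langle r,\cdot\rangle+h_r$. The constant terms cancel. The linear terms differ by $\langle(I-\Pi_W)g_{\mathcal S}(y),\cdot\rangle$, whose $L^1$ norm is at most $\|(I-\Pi_W)g_{\mathcal S}(y)\|$.

With $u=\langle r,r'\rangle$, we have $E\,h_r(\xi)h_{r'}(\xi)=e^u-1-u\le u^2e^{|u|}/2$. Therefore
$$E\Big\{\sum_{j\in\mathcal S}\pi_jh_{r_j}(\xi)\Big\}^2\le\frac{e^\Lambda}2\sum_{j,l\in\mathcal S}\pi_j\pi_l\langle r_j,r_l\rangle^2=\frac{e^\Lambda}2\|M_{\mathcal S}(y)\|_F^2 .$$
The same bound holds for the projected residuals, because $\|\Pi_WM_{\mathcal S}\Pi_W\|_F\le\|M_{\mathcal S}\|_F$. Bound the two $L^1$ norms by $L^2$ norms and integrate over $y$. ∎

The last lemma is the minimum distance method (Devroye and Lugosi, 2001, Chapter 6).

**Lemma 4.** *Given $M\ge2$ Gaussian mixtures $Q_a$ and $n'$ independent observations from any $P$, one can select $\hat a$ in polynomial time so that, with probability at least $0.99$,*
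$$\mathrm{TV}(Q_{\hat a},P)\le3\min_a\mathrm{TV}(Q_a,P)+C\sqrt{\log M/n'}.$$

*Proof.* Let $\mathrm{dist}$ be the largest difference of probabilities over the sets $\{q_a>q_b\}$. It equals TV between two candidates, and it never exceeds TV. Simulate $n'$ draws from each candidate. Choose the candidate whose empirical measure is closest in $\mathrm{dist}$ to that of the data.

By Hoeffding's inequality and a union bound, with probability at least $0.99$ every empirical measure is within $\eta\lesssim\sqrt{\log M/n'}$ of its source. For every $a$ we then have $\mathrm{dist}(Q_{\hat a},P)\le\mathrm{TV}(Q_a,P)+4\eta$. Hence $\mathrm{TV}(Q_{\hat a},Q_a)\le2\,\mathrm{TV}(Q_a,P)+4\eta$, and the triangle inequality finishes the proof. ∎

### A.2 Proof of Theorem 1

The bounds are trivial unless $n\ge\max\{d,C_3k^4\}$. The list is independent of the reserved observations and has at most $n^{Ck^4}$ members. By Lemma 4, it suffices to find one candidate satisfying the stated bound. We follow a single branch of the procedure.

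**Step 0: the correct branch.** Call a component tiny if $w_j<C_0\ell/n$. By Markov's inequality, with probability at least $0.99$ there are at most $100C_0k\ell$ non-reserved observations from tiny components. Take $O$ to be exactly their indices.

Conditionally on $O$, the batches are i.i.d. from the renormalized mixture of the other components. That mixture is within $C_0k\ell/n$ of $P_G$. Rounding its weights to multiples of $n^{-4}$ changes the joint law of all labelled observations by at most $kn^{-3}$ in total variation. These errors are negligible for the theorem. We may thus assume that the weights lie on the grid and are at least $C_0\ell/(2n)$.

By (F3), with probability at least $0.99$ each component $j$ occurs at least $Nw_j/4$ times in $B_0$. With probability at least $0.99$ all noise vectors have norm at most $n/2$.

For a subspace $V$, let $\tilde m_j$ be the lattice point nearest to $m_j$, so that $\|\tilde m_j-m_j\|\le n^{-3}$. Call $(w_j,\tilde m_j)_j$ the *correct guess*. On the two events above it is among those enumerated, and we always follow it. If $d\le k$, then $V_1=\mathbb R^d$ and the correct guess is already a good candidate. So assume $d>k$.

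The correct guess is a function of $V$, and $V$ is always independent of the batch that is applied to it. Let $G^V$ have weights $w_j$ and means $\tilde m_j+r_j$. Drawing a labelled batch from $G^V$ instead of $G$ changes any probability by at most $n^{-2}$. We analyse each step under $G^V$. This mixture has the same weights and residuals as $G$, and its responsibilities are exactly those used by the procedure.

Below, Lemma 1 and (F3) are applied at most $Ck^2T$ times. We take $x=C\ell\lesssim d$, with $C$ large enough that all these applications succeed together with probability at least $0.99$.

**Step 1: principal components.** Apply Lemma 1 to $B_0$, conditionally on the labels and with $a_i=1$. The counts in Step 0 and $d\le n$ give, for the residuals of $V_1$,
$$\Big\|\sum_jw_jr_jr_j^\top\Big\|\le C_1s,\qquad\sum_jw_j\|r_j\|^2\le C_1ks.\tag{A.1}$$
The second bound holds because the matrix has rank at most $k$. Both bounds remain true for every subspace containing $V_1$.

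Define the heavy components by $\mathcal H=\{j:w_j\ge s/\ell^2\}$. Then (A.1) implies
$$\Big\|\sum_{j\in\mathcal H}r_jr_j^\top\Big\|\le C_1\ell^2.\tag{A.2}$$
Since $\ell^2\lesssim d$, choosing $C_2$ large ensures $\|r_j\|\le\tau/2$ for all $j\in\mathcal H$.

**Step 2: one local step.** Fix $t$. Let $\pi_j$ be the responsibilities for $V_t$, and let $r_j'$ be the residuals for $V_{t+1}$. Put
$$A_{lj}=E\{\pi_l(Y)\pi_j(Y)\}=E\{\pi_l(Y)\mathbf 1(J=j)\}.$$
By (F3), for all $l$ and $j$,
$$\sum_{i\in B_t}\pi_l(y_i)\mathbf 1(J_i=j)\ge\frac{N'A_{lj}}2-x,\qquad\sum_{i\in B_t}\pi_l(y_i)^2\le2N'A_{ll}+x.$$
Conditionally on all $(y_i,J_i)$, apply Lemma 1 in $V_t^\perp$ with $a_i=\pi_l(y_i)$. The space $V_{t+1}$ contains the resulting eigenvectors, so
$$\Big\|\sum_{i\in B_t}\pi_l(y_i)\,r'_{J_i}r_{J_i}'^\top\Big\|\lesssim\sqrt{dN'A_{ll}}+d.$$
Let $\lambda_l=\|\sum_{j\in\mathcal H}A_{lj}r_j'r_j'^\top\|$. Combine the last two displays with (A.2), and note that $x\ell^2\lesssim k\le d$. This gives
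$$\lambda_l\le b\sqrt{A_{ll}}+b^2,\qquad b^2=Cd/N'\lesssim Ts^2.$$

Now fix $l\in\mathcal H$ and put $\sigma_l=\|r_l'\|^2\le C_1\ell^2$. Since $A_{ll}\sigma_l\le\lambda_l$, we obtain
$$\sigma_l\lambda_l\le b\sqrt{\sigma_l\lambda_l}+b^2\sigma_l,\qquad\text{and hence}\qquad\sigma_l\lambda_l\le b^2(1+2\sigma_l).$$
Consequently $M'(y)=\sum_{j\in\mathcal H}\pi_j(y)r_j'r_j'^\top$ satisfies
$$E_Y\|M'(Y)\|_F^2=\sum_{l,j\in\mathcal H}A_{lj}\langle r_l',r_j'\rangle^2\le\sum_{l\in\mathcal H}\sigma_l\lambda_l\lesssim kT\ell^2s^2.\tag{A.3}$$

**Step 3: a stable round.** Inequality (A.3) pairs old responsibilities with new residuals, whereas Lemma 3 needs both for the same subspace. We resolve this by an energy argument of the kind used by Frieze and Kannan (1999).

Let $u_j^t=(\Pi_{V_{t+1}}-\Pi_{V_t})\mu_j$. For each $j$ these vectors are orthogonal in $t$, so (A.1) gives $\sum_{t\le T}\sum_jw_j\|u_j^t\|^2\le C_1ks$. Choose $t$ with $\sum_jw_j\|u_j^t\|^2\le C_1ks/T$, and set $V=V_t$. This choice does not depend on $B_+$.

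The residuals for $V$ are $r_j=r_j'+u_j^t$. Therefore
$$M_{\mathcal H}(y)\preceq2M'(y)+2\sum_j\pi_j(y)u_j^tu_j^{t\top}.$$
The Frobenius norm is monotone on positive semidefinite matrices, and it is at most the trace. By (A.3) and the choice of $T$,
$$E_Y\|M_{\mathcal H}(Y)\|_F\lesssim\ell\sqrt{kT}\,s+ks/T\lesssim\ell k^{2/3}s.\tag{A.4}$$

**Step 4: proof of (i).** Split $\mathcal H$ into $\mathcal S=\{j\in\mathcal H:\|r_j\|^2\le\ell/3\}$ and $\mathcal F=\mathcal H\setminus\mathcal S$. We bound the three terms in Lemma 3 with $\Lambda=\ell/3$.

For the first term, $w(\mathcal H^c)\le ks/\ell^2$ by definition, and $w(\mathcal F)\le3C_1ks/\ell$ by (A.1).

For the second term, (A.4) gives $e^{\ell/6}E_Y\|M_{\mathcal S}\|_F\lesssim\ell k^{5/6}s$.

For the third term, write
$$g_{\mathcal S}=\tilde g-\sum_{j\in\mathcal H}\pi_j(\tilde r_j-r_j)-\sum_{j\notin\mathcal H}\pi_j\tilde r_j-g_{\mathcal F}.$$
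By Lemma 2, the first two pieces contribute at most $10\tau\sqrt{k/N}+1/n$ after projection by $I-\Pi_W$. By Cauchy–Schwarz and (A.1), the third contributes at most
$$\sum_{j\notin\mathcal H}w_j\|r_j\|\le\{w(\mathcal H^c)\,C_1ks\}^{1/2}\lesssim ks/\ell .$$
For the fourth, Cauchy–Schwarz along each unit direction gives $\|g_{\mathcal F}(y)\|^2\le\|M_{\mathcal H}(y)\|\sum_{j\in\mathcal F}\pi_j(y)$. Hence
$$E_Y\|g_{\mathcal F}\|\le\{w(\mathcal F)\,E_Y\|M_{\mathcal H}\|_F\}^{1/2}\lesssim k^{5/6}s.$$

Since $\ell k^{5/6}\lesssim k/\ell$, the total is at most $C\{ks/\ell+\sqrt{k\log n/n}\}$. The correct guess for $V^+$ is on the list, and it is within $2n^{-3}$ of the projection of $G^V$ onto $V^+$. The failure probabilities sum to less than $0.1$. This proves (i).

**Step 5: proof of (ii).** The bound is trivial if $R^2>\log n$, so we may assume $R\le\tau/2$. Take $V=V_1$, let $\mathcal S$ contain all components, and let $\Lambda=R^2$.

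We have $\|\tilde m_j\|\le2R$. Put $\bar m=\sum_jw_j\tilde m_j$. Jensen's inequality gives $\sum_jw_jL_{\tilde m_j}(y)\ge e^{\langle\bar m,y\rangle-2R^2}$. With $\varphi$ the standard normal density on $V$,
$$A_{jl}=w_jw_l\int\frac{L_{\tilde m_j}L_{\tilde m_l}}{\sum_iw_iL_{\tilde m_i}}\,\varphi\le w_jw_l\,e^{2R^2+\|\tilde m_j+\tilde m_l-\bar m\|^2/2}\le e^{20R^2}w_jw_l.$$
Therefore, by (A.1),
$$E_Y\|M_{\mathcal S}\|_F^2\le e^{20R^2}\Big\|\sum_jw_jr_jr_j^\top\Big\|_F^2\le e^{20R^2}C_1^2ks^2.$$
Lemma 2 bounds the last term of Lemma 3 by $10\tau\sqrt{k/N}+1/n$. This proves (ii). ∎

### A.3 Proof of Proposition 1

We may assume $n\ge\max\{d,C_3k^2\}$, since otherwise the bound is trivial. Carry out steps 1 and 2 of the procedure, so that (A.1) holds on the correct branch.

Components of weight below $\varepsilon/(6k)$ have total weight at most $\varepsilon/6$. All the others satisfy $\|r_j\|^2\le6C_1k/\varepsilon$. Take an $\varepsilon/6$-net of this ball in $V_1^\perp$. List every mixture obtained by adding net points to the means of a guess for $V_1$.

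One candidate is within $\varepsilon/3+Ck\ell/n$ of $P_G$. By (F4), the logarithm of the list size is at most $C\{kd\log(k/\varepsilon)+k^2\log n\}$. Apply Lemma 4. ∎

### A.4 Proof of Theorem 2

The advantage is nondecreasing in $n$, so take $n=n_*$. Under $\mathbb P_1$ the data matrix is $\Theta+\Xi$, where $\Xi$ is standard Gaussian and independent of $\Theta$. For any such model, Theorem 2.6 of Kunisky et al. (2022) gives
$$\mathrm{Adv}_D^2=\sum_{j=0}^D\frac{E\langle\Theta,\Theta'\rangle^j}{j!},$$
where $\Theta'$ is an independent copy of $\Theta$.

Here $\Theta=R\sum_au_av_a^\top$, where $u_a\in\{0,\pm1\}^n$ records the signed membership in pair $a$. Hence $\langle\Theta,\Theta'\rangle=R^2\langle U,\Gamma\rangle$ for the independent $m\times m$ matrices
$$U_{ab}=\langle u_a,u_b'\rangle,\qquad\Gamma_{ab}=\langle v_a,v_b'\rangle.$$
Odd moments vanish by symmetry.

Let $S$ be a sum of independent symmetric variables, each bounded by $\beta$, with total variance $\nu$. Then $E\cosh(\lambda S)\le e^{\lambda^2\nu}$ for $0\le\lambda\le1/\beta$. Taking $\lambda^2=t/\nu$ yields
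$$ES^{2t}\le(2t)!\,(e\nu/t)^t\qquad\text{for integers }1\le t\le\nu/\beta^2.\tag{A.5}$$
Fix a matrix $A$ with $\|A\|_F=1$. Then $\langle A,\Gamma\rangle$ is such a sum over the $d$ coordinates, with $\nu=1/d$ and $\beta=m/d$. Also $\langle A,U\rangle$ is such a sum over the $n$ observations, with $\nu=nw^2$ and $\beta=1$. So (A.5) applies to both when $1\le t\le D/2$.

Using a $1/2$-net of the Frobenius sphere and $(2t)!\le(2t)^{2t}$, we get
$$E\|U\|_F^{2t}\le5^{m^2}(16e\,t\,nw^2)^t.$$
Conditioning on $U$ now gives
$$\frac{E\langle\Theta,\Theta'\rangle^{2t}}{(2t)!}\le\Big(\frac{eR^4}{dt}\Big)^tE\|U\|_F^{2t}\le5^{m^2}\Big(\frac{16e^2R^4nw^2}d\Big)^t\le5^{m^2}2^{-t}.$$
Summing over $t$ completes the proof. ∎

### A.5 Proof of Corollary 2

Fix $\eta>0$. Suppose that from $\lfloor n_*/2\rfloor$ observations one can compute a set $S$, with polynomial-time membership, such that $P_v(S)-P_0(S)\ge2\eta$ with probability at least $0.9$ for every $v$.

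Compare the frequency of $S$ in another $\lfloor n_*/2\rfloor$ observations with its frequency in an equally large simulated sample from $P_0$. Reject if the first exceeds the second by $\eta$. By Hoeffding's inequality, the rejection probability tends to zero under $\mathbb P_0$ and is at least $0.9-o(1)$ under $\mathbb P_1$. This contradicts Theorem 2 and Assumption 1.

It remains to construct $S$ from an estimate $\widehat Q$ with density $\hat q$. Let $\varphi$ be the density of $P_0$, and let $S_0=\{x:\max_a|\langle x,v_a\rangle|>R/2\}$.

*(a)* Take $m=\lfloor(k-1)/2\rfloor$, $\theta=8\varepsilon$ and $R^2=8\log(8m)$. For large $d$, $n_*$ is then of order $k^2d/(\varepsilon^2\ell^2)$. We have $P_0(S_0)\le1/4$, while each shifted component gives $S_0$ probability at least $7/8$. Hence $\mathrm{TV}(P_v,P_0)\ge\theta/2=4\varepsilon$.

If $\mathrm{TV}(\widehat Q,P_v)\le\varepsilon$, then $S=\{\hat q>\varphi\}$ satisfies
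$$P_v(S)-P_0(S)\ge\mathrm{TV}(\widehat Q,P_0)-\varepsilon\ge2\varepsilon.$$

*(b)* Take $m=1$ and $R^2=8\log(200/\theta)$. For large $d$, $n_*$ is of order $d/\{\theta^2\log^2(e/\theta)\}$. Also $P_0(S_0)\le\theta/100$ and $P_v(S_0)\ge0.99\,\theta$.

Suppose $H(\widehat Q,P_v)\le\sqrt\theta/10$. Every set $A$ then satisfies $|\widehat Q(A)^{1/2}-P_v(A)^{1/2}|\le\sqrt\theta/10$, so $\widehat Q(S_0)\ge0.8\,\theta$. For $S=\{\hat q>4\varphi\}$,
$$\widehat Q(S)\ge\widehat Q(S_0)-4P_0(S_0)\ge0.76\,\theta .$$
It follows that $P_v(S)\ge0.78\,\widehat Q(S)$. Since $P_0(S)\le\widehat Q(S)/4$, we conclude that $P_v(S)-P_0(S)\ge0.4\,\theta$. ∎
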